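\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{const}[thm]{Construction}

\newcommand{\im}{\sqrt{-1}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\Ln}{\mathscr{L}_n}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\st}{{*}}
\newcommand{\nr}{\|\cdot\|}

\title{Analytic torsion for surfaces with cusps:\\ convergent expansions and sharp continuity\\ at singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
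We determine the regularity of the renormalized Quillen norm of a family of hyperbolic surfaces with cusps at the singular fibers, where Finski proved it to be continuous. Its logarithm is a universal multiple of the total length of the pinching geodesics, plus a smooth function of the base point and of the squared lengths. This function is real-analytic if the twisting bundle is flat. We show that for curved bundles its Taylor series can diverge.

The main step is a proof that the hyperbolic metric depends real-analytically on the plumbing parameters $t_j$ and on $1/\ln|t_j|$. It follows that the expansions of Melrose--Zhu and Mazzeo--Swoboda for the Weil--Petersson metric have no logarithmic terms and converge. We also get convergent expansions for the special values of the Selberg zeta function.

For general metrics with cusps, we replace the growth assumptions of the continuity theorem by a necessary and sufficient condition, and we compute the mass that the curvature puts on the discriminant.
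\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the behavior of the Quillen norm of a family of curves with cusps at the points of the base where the curves acquire nodes.

Let $\pi:X\to S$ be a proper surjective holomorphic map of complex manifolds whose fibers $X_\tau$ are connected curves with at worst nodes. Write $\Sigma\subset X$ for the set of nodes, $\Delta=\pi_*\Sigma$ for the discriminant, and $S^\circ=S\setminus|\Delta|$. Fix disjoint holomorphic sections $\sigma_1,\dots,\sigma_m$ avoiding $\Sigma$. Let $D$ be the sum of their images, and put $K=\omega_{X/S}(D)$. Fix also an integer $n\le0$ and a holomorphic vector bundle $\xi$ with a Hermitian metric $h^\xi$ which is smooth on $X$. We set
\[
\kappa=\rk(\xi)\,(6n^2-6n+1)>0 .
\]

By a \emph{cusp norm} we mean a fiberwise smooth norm $\nr_{X/S}$ on $K$ over $\pi^{-1}(S^\circ)\setminus|D|$ such that each marked point of each smooth fiber has a holomorphic coordinate $z$ with $\|dz/z\|_{X/S}=|\ln|z||$. The \emph{Wolpert norm} $\nr^W$ on $\otimes_i\sigma_i^*\omega_{X/S}$ gives length one to the product of the corresponding differentials $dz$. Finski \cite{Fin1} defined the analytic torsion $T$ of the fibers in this setting, and with it the Quillen norm $\nr_Q=T^{1/2}\nr_{L^2}$ on $\det R^\bullet\pi_*(\xi\otimes K^n)^{-1}$. In \cite{Fin2} he studied
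\begin{equation}\label{eq:L}
\begin{aligned}
\Ln&=\det R^\bullet\pi_*(\xi\otimes K^n)^{-12}\otimes(\otimes_i\sigma_i^*\omega_{X/S})^{-\rk(\xi)}\otimes\mathscr O_S(\Delta)^{\rk(\xi)},\\
\nr^{\Ln}&=\nr_Q^{12}\otimes(\nr^W)^{-\rk(\xi)}\otimes(\nr^{\rm div}_\Delta)^{\rk(\xi)},
\end{aligned}
\end{equation}
where $\nr_\Delta^{\rm div}$ gives length one to the canonical section of $\mathscr O_S(\Delta)$.

His continuity theorem \cite[Theorem C3]{Fin2} states that $\nr^{\Ln}$ extends continuously over $S$ if $\Delta$ has normal crossings and $\nr_{X/S}$ obeys certain log-log and Poincar\'e growth conditions (his Assumption S3). His curvature theorem \cite[Theorem D]{Fin2} states that, under similar conditions (Assumption S2), the Chern current of $\nr^{\Ln}$ is the $L^1$-extension $[\Omega]_{L^1}$ of
\begin{equation}\label{eq:Omega}
\Omega=-12\,\pi_*\big[{\rm Td}(K^{-1})\,{\rm ch}(\xi)\,{\rm ch}(K^n)\big]^{[4]}-6\sum_i\sigma_i^*c_1(\xi,h^\xi).
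\end{equation}
Here the characteristic forms are those of $\nr_{X/S}$ and $h^\xi$. The main example for both theorems is the following.

\medskip
\noindent\textbf{Assumption H.} The pointed fibers are stable, and $\|dz\|_{X/S}=\rho^{-1}$, where $\rho^2|dz|^2$ is the complete metric of Gaussian curvature $-1$ on the punctured fiber.
\medskip

Our statements are local on the base. Fix $\tau_0\in S$, and let $k$ be the number of nodes of $X_{\tau_0}$. On a small neighborhood $U$ of $\tau_0$ we have $\Delta=\Delta_1+\dots+\Delta_k$, with one smooth branch $\Delta_j=\{t_j=0\}$, $dt_j\neq0$, for each node. \emph{We never assume that the branches cross normally.} Let $\upsilon$ be a holomorphic frame of $\Ln$ on $U$, and put
\[
L_j=-\ln|t_j|>0,\qquad s_j=1/L_j .
\]
Under Assumption H, let $\ell_j(\tau)$ be the length of the closed geodesic of $X_\tau$ which is pinched at the $j$-th node, and write $\ell^2=(\ell_1^2,\dots,\ell_k^2)$. Removing the nodes and the marked points from $X_{\tau_0}$ leaves a hyperbolic surface with two cusps for each node. Let $(\varphi_{ac})$ be the value at $2$ of its scattering matrix, see \eqref{eq:eis}. Let $\Phi_{ij}$ be the sum of the four entries $\varphi_{ac}$ with $a$ over the $i$-th node and $c$ over the $j$-th.

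Our main result replaces continuity by a complete description of the singularity.

\begin{mthm}[Regularity theorem]\label{thA}
Suppose that Assumption H holds. After shrinking $U$, there are $\epsilon>0$ and a function $G$ such that on $U\cap S^\circ$
\begin{equation}\label{eq:main}
\ln\|\upsilon\|^{\Ln}=\frac{\kappa}{2}\,(\ell_1+\dots+\ell_k)+G(\tau,\ell_1^2,\dots,\ell_k^2),
\end{equation}
with the following regularity.

1) For every $(\xi,h^\xi)$, one can take $G$ smooth on $U\times[0,\epsilon)^k$.

2) If $(\xi,h^\xi)$ is flat, one can take $G$ real-analytic on $U\times(-\epsilon,\epsilon)^k$, with
\begin{equation}\label{eq:Gexp}
G(\tau_0,\ell^2)=G(\tau_0,0)-\frac{\kappa}{24\pi}\sum_{i,j}\Phi_{ij}\,\ell_i^2\ell_j^2+O(|\ell|^6).
\end{equation}

3) If $k=1$ and $c_1(\xi,h^\xi)$ is positive at the node, then for every smooth $G$ satisfying \eqref{eq:main} the Taylor series of $G(\tau_0,\cdot)$ at $0$ has radius of convergence zero.
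\end{mthm}

The second theorem expresses the lengths through the complex structure.

\begin{mthm}[Analyticity of the lengths]\label{thB}
Suppose that Assumption H holds. After shrinking $U$, there are real-analytic functions $B_j$ on $U\times(-\epsilon,\epsilon)^k$ such that on $U\cap S^\circ$
\begin{equation}\label{eq:length}
\frac{2\pi^2}{\ell_j}=L_j+B_j(\tau,\ell^2),
\end{equation}
and $B_j(\tau_0,\ell^2)=B_j(\tau_0,0)-\frac\pi3\sum_i\Phi_{ij}\ell_i^2+O(|\ell|^4)$. The quotient $\ell_j/s_j$ is a real-analytic function of $(\tau,s_1,\dots,s_k)$ near $(\tau_0,0)$, equal to $2\pi^2$ for $s_j=0$. The Wolpert norm of a holomorphic frame is a positive real-analytic function of $(\tau,\ell^2)$.
\end{mthm}

\begin{rem}
a) Thus $\ln\|\upsilon\|^{\Ln}$ is always a smooth function of $(\tau,s)$, and for flat $\xi$ it is a convergent power series in $\tau-\tau_0$, $\overline{\tau-\tau_0}$ and $s$. Theorem \ref{thA}3 shows that convergence for all $\xi$ is false. In all cases
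\[
\ln\|\upsilon\|^{\Ln}=G(\tau_0,0)+\pi^2\kappa\sum_j s_j+O(|s|^2+|\tau-\tau_0|),
\]
so the norm is not H\"older continuous at any point of $|\Delta|$.

b) For metrics which are smooth on $X$, the singularity of the Quillen norm was found by Bismut--Bost \cite{BB}; see \cite{Yos,Eri} for worse singular fibers. For hyperbolic metrics, the value of the continuous extension was computed by Freixas \cite{Fre} and Finski \cite{Fin3}. The strongest earlier results on the higher terms that we know of concern trivial $\xi$. After the work of Wolpert \cite{Wol90} and Obitsu--Wolpert \cite{OW} on the first terms, Melrose--Zhu \cite{MZ} obtained complete asymptotic expansions of the lengths and of the hyperbolic, Weil--Petersson and Takhtajan--Zograf metrics. See also Mazzeo--Swoboda \cite{MS}, and Albin--Rochon--Sher \cite[\S7]{ARS} for spectral applications. These expansions allow powers of $\ln s_j$ and are not claimed to converge.

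c) Melrose and Zhu report in the introduction of \cite{MZ} that the analyticity of $\ell_j$ in $s_j$ was claimed by Wolf--Wolpert \cite{WW}, and they point to an error in the argument. Theorem \ref{thB} proves analyticity when $\tau$ is kept as a separate variable. For the sphere with four punctures, series of this shape are predicted by the semiclassical limit of Liouville theory \cite{ZZ,HJP,HMN}.
\end{rem}

We turn to general cusp norms. Fix a smooth norm $\nr_{\rm sm}$ on $K$ over $X$ and a smooth positive $(1,1)$-form $\omega_0$ on $X$. Write $\nr_{X/S}=e^{-\phi}\nr_{\rm sm}$, and consider the fiberwise Dirichlet energy
\[
E(\tau)=\int_{X_\tau}d\phi\wedge\st d\phi<\infty,\qquad\tau\in S^\circ .
\]

\begin{mthm}[Continuity and curvature]\label{thC}
1) Suppose that $\phi$ extends continuously to $X\setminus(\Sigma\cup|D|)$. Then $\nr^{\Ln}$ extends continuously over $S$ if and only if $E$ does.

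2) Suppose that the Chern current of $\nr^{\Ln}$ on $U\cap S^\circ$ is $\Omega$, and that $\Omega$ is locally integrable on $U$. Suppose that there are constants $e_j$ such that, as $L=\sum L_j\to\infty$,
\[
\int_{X_\tau}|\phi|\,\omega_0=o(L),\qquad E=\sum_je_jL_j+o(L).
\]
Then, as currents on $U$,
\[
c_1\big(\Ln,(\nr^{\Ln})^2\big)=[\Omega]_{L^1}-\frac{\kappa}{2\pi}\sum_je_j\,\delta_{\Delta_j}.
\]
\end{mthm}

\begin{rem}
a) The hypothesis of 1) is one of the conditions in S3. Under S2, the first two hypotheses of 2) hold by \cite{Fin2}, and both integrals are bounded by a power of $\ln L$, so that $e_j=0$. Remark \ref{rem:ex} shows that much faster growth than log-log is allowed, and gives the critical exponents. Assumption S2 also permits singular $h^\xi$, which we do not consider.

b) Theorem \ref{thC} is much easier than the other two, and follows quickly from the anomaly formula. Fiberwise finite energy also appears in Reboulet's work \cite{Reb} on Deligne pairings of semipositive metrics.
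\end{rem}

Now we apply these results to the moduli space $\overline{\mathscr M}_{g,m}$ of stable pointed curves, with $\xi$ trivial. Let $\tau=(w,t)$ be plumbing coordinates centered at a curve with $k$ nodes.

\begin{cor}\label{cor:WP}
In the frame $dw_i,\ dt_j/t_j$, the coefficients of the Weil--Petersson and Takhtajan--Zograf forms are convergent power series in $w,\bar w,t,\bar t,s$. In particular, their asymptotic expansions in $s$ contain no logarithms and converge.
\end{cor}

By the compatibility theorem of \cite{Fin3}, the torsion $T$ of a hyperbolic surface is a constant multiple of $Z(1-n)$ for $n<0$, and of $Z'(1)$ for $n=0$, where $Z$ is the Selberg zeta function. The leading behavior of these values goes back to Wolpert \cite{Wol87}; see also \cite{Fre}.

\begin{cor}\label{cor:Z}
For every $n\le0$ there is a function $P_n$, real-analytic near the origin, such that
\[
T=P_n(w,t,\ell_1,\dots,\ell_k)\prod_{j=1}^k|t_j|^{1/6}\,\ell_j^{\,2n-1}.
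\]
If $n<0$, then $P_n(0)>0$. In particular, each of the functions $Z'(1),Z(2),Z(3),\dots$ is definable in the o-minimal structure $\mathbb R_{\rm an,exp}$ in small plumbing charts, and has finitely many critical values on $\mathscr M_{g,m}$.
\end{cor}

Here is the idea of the proof of Theorem \ref{thB}. Instead of correcting a grafted metric, we write down exact solutions of Liouville's equation on the necks, parametrized by harmonic functions. Their Cauchy data on the boundary of the thick part are analytic in $t_j$ and $\ell_j^2$, and make sense when these are treated as independent variables. We match the Cauchy data by the implicit function theorem, and impose the relation between $t_j$ and $\ell_j$ only at the end. Matching of Cauchy data is a standard gluing technique, see Mazzeo--Pacard \cite{MP}. Applying the implicit function theorem at a nodal curve is familiar from the work of Traizet \cite{Tra}.

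The paper is organized as follows. Section \ref{s2} recalls the results we use and expresses the norm through the energy. Theorems \ref{thB}, \ref{thA} and \ref{thC} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5} respectively. Section \ref{s6} proves the corollaries.

\medskip
\noindent\textbf{Notation.} ``Analytic'' means real-analytic. The unit disc is $\mathbb D$, and $W^s$ is the $L^2$-Sobolev space of order $s$. The Hodge star $\st$ acts along the fibers, with $\st d\ln|x|=d\arg x$. For a frame $e$ of a Hermitian line bundle, $c_1=\frac{1}{\pi\im}\partial\dbar\ln\|e\|$. We shrink $U$ and $\epsilon$ without comment.

\section{The Quillen norm and plumbing families}\label{s2}

In Section \ref{s21} we state the results of \cite{Fin1,Fin2} that we need, and deduce a formula for $\nr^{\Ln}$. In Section \ref{s22} we fix a model for families of stable curves.

\subsection{The Quillen norm and the energy}\label{s21}

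Let $\alpha$ be the Chern form of $(K,\nr_{\rm sm})$. On a punctured fiber, the Chern form of $e^{-\phi}\nr_{\rm sm}$ is $\alpha_\phi=\alpha+\frac1{2\pi}d\st d\phi$. Following \cite{Fin2}, a function on $U$ is \emph{very nice} if it equals $f_0+\sum f_j|t_j|^2\ln|t_j|$ with $f_0,\dots,f_k$ smooth.

Choose holomorphic functions $z_i$ near $\sigma_i(\tau_0)$ so that $(z_i,\tau)$ is a chart in which $D=\{z_i=0\}$. Call a cusp norm over $U$ \emph{standard} if it extends smoothly to $\pi^{-1}(U)\setminus|D|$ and $\|dz_i/z_i\|=|\ln|z_i||$ near $D$. Such a norm satisfies Assumption S1 of \cite{Fin2}.

\begin{thm}[Finski]\label{th:F}
a) The norms \eqref{eq:L} attached to two cusp norms $e^{-\phi_0}\nr_{\rm sm}$ and $e^{-\phi}\nr_{\rm sm}$ satisfy
\[
\ln\frac{\nr^{\Ln}_{\phi}}{\nr^{\Ln}_{\phi_0}}=\int_{X_\tau}(\phi-\phi_0)\Big(\kappa(\alpha_{\phi}+\alpha_{\phi_0})+6(2n-1)c_1(\xi,h^\xi)\Big).
\]

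b) For a standard cusp norm, $\ln\|\upsilon\|^{\Ln}$ is very nice, and the Chern current of $\nr^{\Ln}$ on $U$ is $[\Omega]_{L^1}$.
\end{thm}

Part a) is the anomaly formula \cite[Theorem B]{Fin1} for fixed $h^\xi$, with the Bott--Chern forms of line bundles written out. Part b) is a case of \cite[Theorems C1 and D]{Fin2}, and rests on \cite{BB}.

\begin{prop}\label{pr:key}
There is a very nice function $V$ on $U$ such that, for every cusp norm,
\begin{equation}\label{eq:key}
\ln\|\upsilon\|^{\Ln}=V-\frac{\kappa}{2\pi}E+\int_{X_\tau}\phi\,\big(2\kappa\alpha+6(2n-1)c_1(\xi,h^\xi)\big).
\end{equation}
\end{prop}

\begin{proof}
Near a marked point put $r=-\ln|z_i|$. The potential of any cusp norm has gradient $O(1/r)$ for the metric $|dz_i/z_i|^2$, and two such potentials differ by $O(1/r)$. So we may integrate by parts in Theorem \ref{th:F}a. The result says that the function $V$ defined by \eqref{eq:key} is the same for all cusp norms.

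We compute $V$ with a standard norm whose potential $\phi_0$ is supported in the charts $(z_i,\tau)$. We can take $\phi_0$ to be a smooth function plus $-\chi(z_i)\ln|\ln|z_i||$, with $\chi$ a cut-off function. The latter term is a fixed element of $W^1$, so the last two terms of \eqref{eq:key} are smooth in $\tau$. Now apply Theorem \ref{th:F}b.
\end{proof}

\subsection{Plumbing families}\label{s22}

From here to the end of Section \ref{s4} we work under Assumption H. Let $\widetilde C$ be the normalization of $X_{\tau_0}$. Let $A\subset\widetilde C$ consist of the marked points and the preimages of the nodes, and put $C^\circ=\widetilde C\setminus A$. We write $a\to j$ if $a$ lies over the $j$-th node; the other point over this node is then $a'$.

For a large constant $\beta>0$ there are coordinates $x_a$ on disjoint discs $\{|x_a|\le2\}$ centered at the points $a\in A$, in which the hyperbolic metric of $C^\circ$ is
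\begin{equation}\label{eq:cusp}
(\beta-\ln|x_a|)^{-2}\,|dx_a/x_a|^2 .
\end{equation}
The \emph{thick part} is $M=\widetilde C\setminus\bigcup_a\{|x_a|<1\}$. The circle $\Gamma_a=\{|x_a|=1\}$ is oriented by $d\arg x_a$, which is opposite to its orientation as a part of $\partial M$.

\begin{const}
Choose smooth Beltrami differentials $\nu_1,\dots,\nu_d$ which vanish on the discs $\{|x_a|\le2\}$ and give a basis of $H^1(\widetilde C,T\widetilde C(-A))$. For small $w\in\mathbb C^d$ put $\nu=\sum w_i\nu_i$. Give $M$ the complex structure in which $\vartheta=dz+\nu\,d\bar z$ has type $(1,0)$, where $z$ is a local coordinate of $\widetilde C$. For small $t\in\mathbb C^k$, attach to $M$ the disc $\{|x_a|\le1\}$ for each marked point $a$, and the \emph{neck}
\[
\{x_ax_{a'}=t_j,\ |x_a|\le1,\ |x_{a'}|\le1\}
\]
for each node. The resulting family is the Kuranishi family of the pointed curve $X_{\tau_0}$, see \cite[p.~434]{Wol90} and \cite[\S5.1]{Fin2}. Thus $X|_U$ is its pull-back by a holomorphic map $\tau\mapsto(w(\tau),t(\tau))$.

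Choose a smooth conformal metric $\rho^2|dz|^2$ on $C^\circ$ which equals $|dx_a/x_a|^2$ for $|x_a|\le2$. Let $g_w$ be the metric equal to $\rho^2|\vartheta|^2$ on $M$ and to $|dx_a/x_a|^2$ on the necks and punctured discs, and let $dv$ be its area form. It defines a smooth norm on $K$, with $\|\vartheta\|=\rho^{-1}$ and $\|dx_a/x_a\|=1$. We take this norm as $\nr_{\rm sm}$.
\end{const}

We may use the functions $t_j(\tau)$ as equations of the branches $\Delta_j$, since another choice changes $L_j$ by an analytic function of $\tau$. The hyperbolic metric is $e^{2\phi}g_w$, where $\phi$ solves Liouville's equation
\begin{equation}\label{eq:liou}
d\st d\phi=e^{2\phi}dv-2\pi\alpha .
\end{equation}

\begin{lem}\label{le:ref}
The form $\alpha$ vanishes on the necks and discs. On $M\times\{(w,t)\}$, the coefficients of $g_w$ and $\alpha$ do not depend on $t$, and are analytic in $w$ with values in $C^l(M)$ for every $l$. The coefficient of a holomorphic section of a power of $K$, in the frame given by $\vartheta$, is holomorphic in $(w,t)$.
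\end{lem}

\begin{proof}
The $(1,0)$-forms of the total space are spanned by $\vartheta$, $dw_i$, $dt_j$, and
$d\vartheta=\nu_z\,\vartheta\wedge d\bar z+\sum\nu_i\,dw_i\wedge d\bar z$. Hence $\dbar\vartheta=-\nu_z(1-|\nu|^2)^{-1}\,\overline\vartheta\otimes\vartheta$ in the bundle $K$. This gives the last claim. Together with $\|\vartheta\|=\rho^{-1}$, it shows that the coefficients of $\alpha$ are polynomials in $w$, $\bar w$ and $(1-|\nu|^2)^{-1}$, with coefficients smooth on $M$.
\end{proof}

\section{Uniformization near a nodal curve: a proof of Theorem \ref{thB}}\label{s3}

In Section \ref{s31} we construct solutions of \eqref{eq:liou} on the necks and discs. In Section \ref{s32} we match them with a solution on $M$. In Section \ref{s33} we deduce Theorem \ref{thB}.

\subsection{Exact solutions on the necks}\label{s31}

The function $\sn_\mu(r)=\sin(\sqrt\mu\,r)/\sqrt\mu$ is entire in $(\mu,r)$. Where it is positive, put $\psi_\mu=-\ln\sn_\mu$. With a prime denoting $\partial_r$, we have
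\begin{gather}
\psi_\mu''=\psi_\mu'^{\,2}+\mu=e^{2\psi_\mu},\qquad 2\mu\,\partial_\mu\psi_\mu=1+r\psi_\mu',\label{eq:psi}\\
\psi_\mu(r)=-\ln r+\sum_{p\ge1}\frac{\zeta(2p)}{p\,\pi^{2p}}\,\mu^pr^{2p}\qquad(r>0,\ |\mu|r^2<\pi^2).\label{eq:psiser}
\end{gather}

Let $\mathcal H^s$ be the space of real harmonic functions in $W^s(\mathbb D)$. Take $h=(h_a)\in(\mathcal H^3)^A$ with each $h_a$ close to the constant $\beta$, and take small $\mu\in\mathbb R^k$. Put
\[
b_a=h_a(0),\qquad B_j=\sum_{a\to j}b_a .
\]
If $a\to j$, set $t_a=t_j$ and $\mu_a=\mu_j$. If $a$ is a marked point, set $t_a=\mu_a=0$ and $h_{a'}=b_{a'}=0$. For $|t_a|\le|x|\le1$, $x\ne0$, and $y=t_a/x$, define
\begin{equation}\label{eq:model}
\begin{aligned}
r_a&=-\ln|x|+h_a(x)-h_{a'}(y)+b_{a'},\\
\eta_a&=\ln|2x\,\partial_xr_a|=\ln\big|1-2x\,(\partial_xh_a)(x)-2y\,(\partial_yh_{a'})(y)\big|,\\
\phi_a&=\psi_{\mu_a}(r_a)+\eta_a .
\end{aligned}
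\end{equation}
We view these as functions on the neck or disc through $x=x_a$, $y=x_{a'}$.

Since $W^3(\mathbb D)\subset C^1(\overline{\mathbb D})$, the functions $r_a+\ln|x|-\beta$ and $\eta_a$ are uniformly small. Both are real parts of single-valued holomorphic functions. Therefore
\begin{equation}\label{eq:period}
d\st dr_a=d\st d\eta_a=0,\qquad dr_a\wedge\st dr_a=e^{2\eta_a}dv,\qquad\oint_{\Gamma_a}\st dr_a=-2\pi .
\end{equation}
By \eqref{eq:psi} and \eqref{eq:period}, $\phi_a$ solves \eqref{eq:liou} wherever $\sn_{\mu_a}(r_a)>0$. This holds near $\Gamma_a$, and on the whole punctured disc if $t_a=0$ and $\mu_a\le0$.

\begin{lem}\label{le:close}
Let $a\to j$ and $t_j\neq0$. Suppose that $\mu_j=\lambda_j^2$, where $\lambda_j>0$ and
\begin{equation}\label{eq:close}
\pi/\lambda_j=L_j+B_j .
\end{equation}
Then $\phi_a$ and $\phi_{a'}$ are defined and equal on the whole neck. The core of the neck is homotopic to a closed geodesic of $e^{2\phi_a}g_w$ of length $2\pi\lambda_j$.
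\end{lem}

\begin{proof}
By \eqref{eq:model}, $\eta_a=\eta_{a'}$ and $r_a+r_{a'}=L_j+B_j=\pi/\lambda_j$. Both $r_a$ and $r_{a'}$ are positive, so $\sn_{\mu_j}(r_a)=\sn_{\mu_j}(r_{a'})>0$. The function $r_a$ is strictly monotone along rays, so $\{r_a=\pi/2\lambda_j\}$ is a simple closed curve homotopic to the core. The metric equals $\sn_{\mu_j}(r_a)^{-2}(dr_a^2+(\st dr_a)^2)$, and $\sn_{\mu_j}'$ vanishes at $\pi/2\lambda_j$. So this curve is a geodesic, and its length is $2\pi\lambda_j$ by \eqref{eq:period}.
\end{proof}

\subsection{Matching the Cauchy data}\label{s32}

In this subsection the parameters $\bp=(w,t,\mu)\in\mathbb C^d\times\mathbb C^k\times\mathbb R^k$ are independent: we do not impose \eqref{eq:close}. Let $e^{2\phi^\circ}g_0$ be the hyperbolic metric of $C^\circ$.

\begin{prop}\label{pr:match}
There is an analytic map $\bp\mapsto(\phi,h)\in W^2(M)\times(\mathcal H^3)^A$, defined near $\bp=0$ and equal to $(\phi^\circ,\beta)$ at $0$, such that $\phi$ solves \eqref{eq:liou} on $M$ and has the same Cauchy data as $\phi_a$ on each $\Gamma_a$.
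\end{prop}

\begin{proof}
Write $\varrho=|x_a|$. Consider
\[
\mathcal F(\phi,h,\bp)=\Big(d\st d\phi-e^{2\phi}dv+2\pi\alpha,\ \ (\phi-\phi_a)|_{\Gamma_a},\ \ \partial_\varrho(\phi-\phi_a)|_{\Gamma_a}\Big),
\]
with values in $L^2(M)\times W^{3/2}(\partial M)\times W^{1/2}(\partial M)$. By \eqref{eq:cusp}, it vanishes at $(\phi^\circ,\beta,0)$.

\textbf{Step 1.} The map $\mathcal F$ is analytic. Write $h_{a'}(y)-b_{a'}=\operatorname{Re}\sum_{i\ge1}c_iy^i$. The $c_i$ are linear in $h_{a'}$, and $|c_i|\le2\sup|h_{a'}|$. So for $|t_a|<1/4$ the series $\sum c_it_a^ix^{-i}$ converges normally in $W^3$ of the annulus $\{1/2\le|x|\le1\}$. Thus $(h,t)\mapsto r_a$ is analytic with values in this space. In dimension two, $W^2$ is a Banach algebra of continuous functions. Hence $\eta_a$, $\phi_a$ and $e^{2\phi}$ are analytic with values in $W^2$. The trace theorem and Lemma \ref{le:ref} complete the step.

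\textbf{Step 2.} The differential of $\mathcal F$ in $(\phi,h)$ at $(\phi^\circ,\beta,0)$ is
\[
\mathcal D(\dot\phi,\dot h)=\Big(d\st d\dot\phi-2e^{2\phi^\circ}\dot\phi\,dv,\ \ (\dot\phi-\dot\phi_a)|_{\Gamma_a},\ \ \partial_\varrho(\dot\phi-\dot\phi_a)|_{\Gamma_a}\Big),
\]
where
\begin{equation}\label{eq:lin}
\dot\phi_a=-\frac{\dot h_a}{\beta-\ln\varrho}-\varrho\,\partial_\varrho\dot h_a .
\end{equation}
We claim that $\mathcal D$ is Fredholm of index zero. Put $f_a=-\dot h_a/\beta-\varrho\,\partial_\varrho\dot h_a$. The map $\dot h_a\mapsto f_a$ multiplies the $i$-th Fourier mode by $-(|i|+1/\beta)$, so it is an isomorphism $\mathcal H^3\to\mathcal H^2$. On $\Gamma_a$ we have $\dot\phi_a=f_a$ and $\partial_\varrho\dot\phi_a=\partial_\varrho f_a-\dot h_a/\beta^2$. So replacing $\dot\phi_a$ by $f_a$ changes $\mathcal D$ by a compact operator.

It remains to see that the new operator is bijective. The trace map $W^2(M)\to W^{3/2}(\partial M)\times W^{1/2}(\partial M)$ is onto, so we only need unique solvability for data of the form $(\gamma,0,0)$. The vanishing of the last two components means that $\dot\phi$ and the $f_a$ glue to a function $F\in W^2(\widetilde C)$. The remaining conditions then read
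\[
d\st dF-2\cdot\mathbf 1_M\,e^{2\phi^\circ}F\,dv=\mathbf 1_M\,\gamma .
\]
The potential is bounded, nonnegative, and nonzero on each component of the compact surface $\widetilde C$. So there is exactly one solution in $W^2(\widetilde C)$.

\textbf{Step 3.} The operator $\mathcal D$ is injective. Each $\dot\phi_a$ solves the linearization of \eqref{eq:liou} on the punctured disc, being a derivative of a family of solutions. By \eqref{eq:lin} it tends to $0$ at the puncture. So an element of the kernel glues to a weak, hence smooth, solution of $d\st dF=2e^{2\phi^\circ}F\,dv$ on $C^\circ$ which tends to $0$ at all cusps. The maximum principle gives $F=0$. Then $\dot\phi=0$ and $f_a|_{\Gamma_a}=0$, so $\dot h=0$.

Thus $\mathcal D$ is an isomorphism, and the analytic implicit function theorem in Banach spaces applies.
\end{proof}

From now on $\phi$, $h_a$, $b_a$, $B_j$ and the functions \eqref{eq:model} are those given by Proposition \ref{pr:match}. We next compute their first variation in $\mu$. Eisenstein series appear here as they do in \cite{OW}.

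In the cusp $a$ of $C^\circ$, let $Y=(\beta-\ln|x_a|)/2\pi$ be the usual height. The Eisenstein series $\mathcal E_c$ of the cusp $c$ at the point $2$, extended by zero to the other components of $C^\circ$, solves $d\st d\mathcal E_c=2e^{2\phi^\circ}\mathcal E_c\,dv$. In the cusp $a$,
\begin{equation}\label{eq:eis}
\mathcal E_c=\delta_{ac}Y^2+\varphi_{ac}Y^{-1}+O(e^{-Y}),
\end{equation}
and the matrix $(\varphi_{ac})$ is symmetric \cite{Iwa}.

\begin{lem}\label{le:eis}
At $\bp=0$ we have $\partial B_j/\partial\mu_i=-\frac{4\pi^3}{3}\Phi_{ij}$.
\end{lem}

\begin{proof}
Let a dot denote $\partial/\partial\mu_i$ at $\bp=0$. The functions $\dot\phi$ and $\dot\phi_a$ glue to a solution $F$ of the linearized equation on $C^\circ$. By \eqref{eq:psiser} and \eqref{eq:lin}, in the cusp $a$ we have
\[
F=\dot\mu_a\frac{(2\pi Y)^2}{6}-\frac{\dot b_a}{2\pi Y}+O(e^{-Y}).
\]
The maximum principle gives $F=\frac{2\pi^2}{3}\sum_{c\to i}\mathcal E_c$. Hence $\dot b_a=-\frac{4\pi^3}{3}\sum_{c\to i}\varphi_{ac}$.
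\end{proof}

We shall also need coordinates adapted to the metric. Let $H_a$ be holomorphic on $\mathbb D$, with $\operatorname{Re}H_a=h_a$ and $H_a(0)=b_a$. For $a\to j$ and $(x,y)\in\mathbb D^2$ put
\begin{equation}\label{eq:uv}
u=x\,e^{-H_a(x)+H_{a'}(y)-b_{a'}},\qquad v=y\,e^{-H_{a'}(y)+H_a(x)-b_a}.
\end{equation}
On the neck $\{xy=t_j\}$ we have
\begin{equation}\label{eq:uv2}
uv=\hat t_j:=t_je^{-B_j},\qquad|u|=e^{-r_a},\qquad|v|=e^{-r_{a'}},\qquad e^{2\phi_a}g_w=\frac{|du/u|^2}{\sn_{\mu_j}(r_a)^2}.
\end{equation}
For $\bp=0$ the map \eqref{eq:uv} is multiplication by $e^{-\beta}$. Put $R=\beta+\ln4$. For small $\bp$ the map is therefore injective on $\{|x|,|y|<1/2\}$. The image of this set contains a fixed neighborhood of the bidisc $\{|u|,|v|\le e^{-R}\}$, and $\{|x|,|y|\le1/8\}$ is sent into the interior of that bidisc. The map and its inverse extend holomorphically to a complexification of the space of parameters $\bp$. At a marked point we use $u=xe^{-H_a(x)}$ in the same way.

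\subsection{Proof of Theorem \ref{thB}}\label{s33}

The equations \eqref{eq:close} can be written as
\[
\lambda_j\big(1+s_jB_j(w,t,\lambda_1^2,\dots,\lambda_k^2)\big)=\pi s_j,\qquad j=1,\dots,k .
\]
Treat $s$ as an independent variable. At the origin the Jacobian in $\lambda$ is the identity, so there is an analytic solution $\lambda(w,t,s)$. It satisfies $\lambda_j/s_j=\pi/(1+s_jB_j)$.

Now let $\tau\in S^\circ$ be close to $\tau_0$. Take $s_j=1/L_j(\tau)$ and $\mu_j=\lambda_j^2$; note that $\lambda_j>0$. By Lemma \ref{le:close} and Proposition \ref{pr:match}, $\phi$ and the $\phi_a$ glue to a $W^2_{\rm loc}$ solution of \eqref{eq:liou} on the punctured fiber, which is smooth by elliptic regularity. Near a marked point the corresponding metric is $|du|^2/|u\ln|u||^2$. It is thus complete, and so it is the hyperbolic metric. By Lemma \ref{le:close},
\begin{equation}\label{eq:mu}
\ell_j=2\pi\lambda_j,\qquad\mu_j=\ell_j^2/4\pi^2 .
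\end{equation}
From now on we regard functions of $\bp$ as functions of $(\tau,\ell^2)$, through \eqref{eq:mu} and $\tau\mapsto(w,t)$. Then \eqref{eq:close} is \eqref{eq:length}, and Lemma \ref{le:eis} gives the expansion of $B_j$. The claim about $\ell_j/s_j$ follows from the formula for $\lambda_j/s_j$. Finally, $du=e^{-b_a}dx_a$ at a marked point, so the Wolpert norm of $dx_a$ is $e^{b_a}$. \qed

\section{Regularity of the Quillen norm: a proof of Theorem \ref{thA}}\label{s4}

We now evaluate \eqref{eq:key} for the hyperbolic metric. Section \ref{s41} treats the energy, and Section \ref{s42} the term involving $c_1(\xi,h^\xi)$. Section \ref{s43} concludes.

\subsection{The energy of the hyperbolic metric}\label{s41}

The energy density of \eqref{eq:model} has an explicit primitive. Put
\[
\Theta_a=\big(\psi_{\mu_a}'(r_a)-\mu_ar_a\big)\,\st dr_a+\big(2\psi_{\mu_a}(r_a)+\eta_a\big)\,\st d\eta_a .
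\]
By \eqref{eq:psi} and \eqref{eq:period}, $d\Theta_a=d\phi_a\wedge\st d\phi_a$. Define
\[
Q(\bp)=2\int_M\phi\,\alpha-\frac1{2\pi}\int_Md\phi\wedge\st d\phi-\frac1{2\pi}\sum_{a\in A}\oint_{\Gamma_a}\Theta_a .
\]
This function is analytic near $\bp=0$, by Proposition \ref{pr:match}, Step 1 of its proof, and the trace theorem.

\begin{prop}\label{pr:energy}
a) For the hyperbolic metric of $X_\tau$, $\tau\in U\cap S^\circ$, we have
\[
2\int_{X_\tau}\phi\,\alpha-\frac{E}{2\pi}=\frac12\sum_j\ell_j+Q .
\]

b) On $\{w=t=0\}$ we have $dQ=\sum_j\mu_j\,dB_j$.
\end{prop}

\begin{proof}
a) If $a$ is a marked point, the integral of $\Theta_a$ over $\{|x_a|=\delta\}$ tends to $0$ with $\delta$. So the energy of the disc is $\oint_{\Gamma_a}\Theta_a$.

On the $j$-th neck, $r_{a'}=\pi/\lambda_j-r_a$. Hence $\psi_{\mu_j}'(r_{a'})=-\psi_{\mu_j}'(r_a)$ and $\st dr_{a'}=-\st dr_a$, which gives $\Theta_a=\Theta_{a'}+\pi\lambda_j\,\st dr_{a'}$. By Stokes' formula and \eqref{eq:period}, the energy of the neck is
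\[
\oint_{\Gamma_a}\Theta_a+\oint_{\Gamma_{a'}}\Theta_a=\oint_{\Gamma_a}\Theta_a+\oint_{\Gamma_{a'}}\Theta_{a'}-2\pi^2\lambda_j .
\]
Since $2\pi^2\lambda_j=\pi\ell_j$, this proves a).

b) By analyticity it suffices to consider points where all $\mu_j<0$. There each $\phi_a$ is defined on the whole punctured disc. Let a dot denote a derivative in $\mu$. Green's formula on $M$, together with \eqref{eq:liou} and its derivative $d\st d\dot\phi=2e^{2\phi}\dot\phi\,dv$, gives
\[
-2\pi\dot Q=\sum_a\oint_{\Gamma_a}\Xi_a,\qquad\Xi_a=\dot\Theta_a-2\dot\phi_a\,\st d\phi_a+\st d\dot\phi_a .
\]
The same two equations show that $\Xi_a$ is closed on the punctured disc. So we may compute its period as $x\to0$.

The functions $\eta_a$ and $h_a-b_a$ are $O(|x|)$, and so are their derivatives in $\mu$ and along the cylinder. The function $\psi=\psi_{\mu_a}(r_a)$ and the derivatives of it that occur grow at most linearly in $r_a$. Thus, up to terms tending to $0$,
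\[
\Xi_a=-\Big(\dot b_a\,(2\psi''-\mu_a-2\psi'^{\,2})+\dot\mu_a\,(2\partial_\mu\psi'-r_a-2\psi'\partial_\mu\psi)\Big)\,d\arg x .
\]
By \eqref{eq:psi}, the coefficient of $\dot b_a$ is $\mu_a$. For a marked point $\dot\mu_a=0$. Otherwise, $\mu_a$ times the coefficient of $\dot\mu_a$ equals $r_a(\psi''-\mu_a-\psi'^{\,2})=0$. Hence $\oint_{\Gamma_a}\Xi_a=-2\pi\mu_a\dot b_a$, and b) follows.
\end{proof}

\subsection{The contribution of the twisting bundle}\label{s42}

Put $I(\tau)=\int_{X_\tau}\phi\,c_1(\xi,h^\xi)$. We begin with a lemma on integrals in one variable.

\begin{lem}\label{le:J}
Let $g(p,q,\tau,\mu)$ be a smooth function for $p,q\in\mathbb R$ and $(\tau,\mu)$ near $(\tau_0,0)$. For $\mu_j>0$ put $\lambda=\sqrt{\mu_j}$. Then
\[
J(\tau,\mu)=\int_R^{\pi/2\lambda}g\big(e^{-2r},e^{2r-2\pi/\lambda},\tau,\mu\big)\,\frac{dr}{\sn_{\mu_j}(r)^2}
\]
extends smoothly to $\mu_j\ge0$ near $(\tau_0,0)$.
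\end{lem}

\begin{proof}
The term $g(0,0,\tau,\mu)$ contributes $-g(0,0,\tau,\mu)\psi_{\mu_j}'(R)$, which is smooth. So we may assume that $g=pg_1+qg_2$, with $g_1,g_2$ smooth.

On the interval of integration, $q=e^{2r-2\pi/\lambda}\le e^{-r}e^{-\pi/2\lambda}$. Each derivative of $q$ is $O(\lambda^{-N}q)$ for some $N$, hence $O(e^{-r})$. Also, $r^2\sn_{\mu_j}(r)^{-2}$ is a smooth function of $\mu_jr^2\in[0,\pi^2/4]$, so its derivatives grow at most polynomially in $r$. Therefore every derivative of the integrand in $(r,\tau,\mu)$ is $O(e^{-r/2})$, uniformly in the parameters. The terms that come from differentiating the upper limit are $O(\lambda^{-N}e^{-\pi/4\lambda})$. So all derivatives of $J$ stay bounded as $\mu_j\to0$, which proves the lemma.
\end{proof}

\begin{prop}\label{pr:smooth}
There is a smooth function $\widetilde I$ on $U\times[0,\epsilon)^k$ with $I(\tau)=\widetilde I(\tau,\mu(\tau))$ on $U\cap S^\circ$.
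\end{prop}

\begin{proof}
Complete $t_j$ to coordinates $(t_j,\tau')$ on $U$. Then $(x,y,\tau')$ are coordinates on $X$ near the $j$-th node. By cutting off a local potential, choose a smooth function $f_j(x,y,\tau')$, supported in $\{|x|,|y|<1/8\}$, with $c_1(\xi,h^\xi)=\frac{\im}{\pi}\partial\dbar f_j$ near the node. The form $\gamma=c_1(\xi,h^\xi)-\frac{\im}{\pi}\sum\partial\dbar f_j$ vanishes near the nodes. Integration by parts and \eqref{eq:liou} give
\[
I=\int_{X_\tau}\phi\,\gamma+\frac1{2\pi}\sum_j\int_{X_\tau}f_j\,e^{2\phi}dv .
\]

The first integral is taken over fixed domains: $M$, annuli $\{\delta\le|x_a|\le1\}$, and the discs around the marked points. On $M$ and on the annuli, $\phi$ is analytic in $\bp$ with values in continuous functions. On a disc the same is true of
\[
\phi_a+\ln(\beta-\ln|x|)=\eta_a-\ln\Big(1+\frac{h_a-\beta}{\beta-\ln|x|}\Big),
\]
and $\ln(\beta-\ln|x|)$ is integrable against smooth forms. Since $\gamma$ is smooth, the first integral is smooth in $(\tau,\mu)$.

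For the other integrals we use the coordinates \eqref{eq:uv}. In them $f_j$ becomes a smooth function of $(u,v,\tau,\mu)$, supported in $\{|u|,|v|<e^{-R}\}$. By \eqref{eq:uv2}, the rotations $(u,v)\mapsto(e^{\im\theta}u,e^{-\im\theta}v)$ preserve the fiber and its area form. So we may replace $f_j$ by its average over these rotations.

By Schwarz's theorem \cite{Sch}, a smooth function invariant under a linear action of a compact group is a smooth function of the generating invariant polynomials. The average is thus a smooth function of $|u|^2$, $|v|^2$, $uv$, $\tau$ and $\mu$. On the fiber $uv=\hat t_j$, which is itself smooth in $(\tau,\mu)$. After this substitution the average has the form $g(|u|^2,|v|^2,\tau,\mu)$, with $g$ smooth. On the fiber, $|u|^2=e^{-2r_a}$ and $|v|^2=e^{2r_a-2\pi/\lambda_j}$. Cutting the neck along its geodesic, we get two integrals of the kind treated in Lemma \ref{le:J}.
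\end{proof}

\begin{prop}\label{pr:div}
Suppose that $k=1$ and that $c_1(\xi,h^\xi)$ is positive at the node. Along the disc $\{\tau'=\tau'_0\}$, the asymptotic series of $I$ in powers of $\mu$ has radius of convergence zero.
\end{prop}

\begin{proof}
Along this disc $|\tau-\tau_0|=O(|t|)$, and $|t|=O(\mu^N)$ for all $N$. So the integrals over $M$ and over the discs around the marked points have the same asymptotic series as their values at $(\tau_0,\mu)$. These values are analytic in $\mu$.

Consider the half $\{|t|^{1/2}\le|x|\le1\}$ of the neck, where $x=x_a$. On it $|y|\le|t|^{1/2}$ and $dy=-y\,dx/x$. Therefore the restriction of $c_1(\xi,h^\xi)$ to it is $\gamma_a+O(|t|)\,dv$, where $\gamma_a$ is the restriction to the branch $\{y=0\}$. Moreover $\lambda r_a\le2\pi/3$ there, and evaluating $r_a$ and $\eta_a$ at $\bp=(0,0,\mu)$ changes $\phi_a$ by $O(|t|^{1/2})$.

Insert \eqref{eq:psiser}, truncated with a remainder $O(\mu^Nr_a^{2N})$. Every power of $r_a$ is integrable against $\gamma_a$, and the disc $\{|x|<|t|^{1/2}\}$ contributes $O(|t|^{1/2})$ to its integral. The terms $\eta_a-\ln r_a$ give an analytic function of $\mu$. So, modulo a convergent series, the asymptotic series of $I$ is
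\[
\sum_{p\ge1}m_p(\mu)\,\mu^p,\qquad m_p(\mu)=\frac{\zeta(2p)}{p\,\pi^{2p}}\sum_{a\to1}\int_{\mathbb D}\big(h_a(x)-\ln|x|\big)^{2p}\gamma_a,
\]
where $h_a$ is taken at $\bp=(0,0,\mu)$.

Put $A_p=(2p)!/(p\,(2\pi)^{2p})$. Writing $x=e^{-r+\im\theta}$, we have $\gamma_a=(C_ae^{-2r}+O(e^{-3r}))\,dr\,d\theta$ with $C_a>0$. Since $h_a=\beta$ at $\mu=0$, the quotient $m_p(0)/A_p$ has a positive limit. On the other hand, $h_a$ extends holomorphically to a complex disc $\{|\mu|\le\epsilon\}$, with $|h_a|\le2\beta$. On this disc
\[
|m_p(\mu)|\le\frac{C}{p\,\pi^{2p}}\int_0^\infty(r+2\beta)^{2p}e^{-2r}dr\le C'A_p .
\]
By Cauchy's inequalities, the total coefficient of $\mu^p$ in the series is
\[
m_p(0)+O\Big(\sum_{q<p}\epsilon^{q-p}A_q\Big)=m_p(0)+o(A_p),
\]
because $A_{q+1}/A_q\to\infty$. So the coefficients grow like $A_p$, and the series diverges.
\end{proof}

\subsection{Proof of Theorem \ref{thA}}\label{s43}

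By Propositions \ref{pr:key} and \ref{pr:energy}a,
\begin{equation}\label{eq:final}
\ln\|\upsilon\|^{\Ln}-\frac\kappa2\sum_j\ell_j=V+\kappa Q+6(2n-1)I .
\end{equation}

1) By \eqref{eq:close}, we have
\[
|t_j|^2\ln|t_j|=(B_j-\pi/\sqrt{\mu_j})\,e^{2B_j-2\pi/\sqrt{\mu_j}} .
\]
This is a smooth function of $(\tau,\mu)$ for $\mu_j\ge0$. So the very nice function $V$ is of the required form. The same holds for $Q$, which is analytic, and for $I$, by Proposition \ref{pr:smooth}.

2) If $\xi$ is flat, then $I=0$. We show that $V$ is analytic on $U$. Compute it with the standard norm whose potential is $\phi_0=-\chi(x_a)\ln|\ln|x_a||$ near the marked points and zero elsewhere. For this norm the last two terms of \eqref{eq:key} are constant. Its Chern form is $\alpha+\frac{\im}{\pi}\partial\dbar\phi_0$. The two summands have disjoint supports, and the second has square zero. So Theorem \ref{th:F}b gives
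\[
\frac{1}{\pi\im}\,\partial\dbar V=-\kappa\,\pi_*[\alpha^2]
\]
as currents on $U$. The right-hand side is analytic by Lemma \ref{le:ref}. Thus $V$ has analytic Laplacian, and is analytic.

Take $G=V+\kappa Q$. Proposition \ref{pr:energy}b and Lemma \ref{le:eis} give
\[
Q(0,0,\mu)=Q(0)-\frac{2\pi^3}{3}\sum_{i,j}\Phi_{ij}\,\mu_i\mu_j+O(|\mu|^3).
\]
By \eqref{eq:mu}, this is \eqref{eq:Gexp}.

3) Along the disc of Proposition \ref{pr:div}, $\tau-\tau_0$ vanishes to infinite order in $\mu$. So, for any smooth $G$, the Taylor series of $G(\tau_0,\cdot)$ is the asymptotic series of the right-hand side of \eqref{eq:final}. The series of $V$ is constant and that of $Q$ converges. Since $2n-1\ne0$, the claim follows from Proposition \ref{pr:div}. \qed

\section{General cusp norms: a proof of Theorem \ref{thC}}\label{s5}

In this section we drop Assumption H. Put $\gamma=2\kappa\alpha+6(2n-1)c_1(\xi,h^\xi)$ and $\Lambda(\tau)=\int_{X_\tau}\phi\,\gamma$. Then \eqref{eq:key} reads
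\begin{equation}\label{eq:key2}
\ln\|\upsilon\|^{\Ln}=V-\frac{\kappa}{2\pi}E+\Lambda,
\end{equation}
with $V$ continuous.

\begin{proof}[Proof of Theorem \ref{thC}1]
Near each node of $X_{\tau_0}$ choose coordinates in which $\pi$ is $(x,y,\tau')\mapsto(xy,\tau')$. Near each marked point choose coordinates $(x,\tau)$ with $D=\{x=0\}$. Rescale them so that they are defined for $|x|,|y|\le1$. The part of a nearby smooth fiber inside these charts is a union of cylinders: the punctured discs, and the half-necks $\{|y|\le|x|\}$ and $\{|x|\le|y|\}$. On each cylinder write the larger coordinate as $e^{-r+\im\theta}$, $r\ge0$.

On these cylinders $|\gamma|\le Ce^{-2r}dr\,d\theta$. Since $\phi$ is uniformly bounded on $\{r=0\}$, the Cauchy--Schwarz inequality gives $\int|\phi(r,\theta)|\,d\theta\le C(1+\sqrt{rE})$. For $N\ge0$, let $\Lambda_N$ be the integral of $\phi\gamma$ over the fiber with the sets $\{r>N\}$ removed. By the hypothesis, $\Lambda_N$ has a finite limit at $\tau_0$. The two bounds give
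\begin{equation}\label{eq:tail}
|\Lambda-\Lambda_N|\le Ce^{-N}(1+\sqrt E).
\end{equation}

Suppose that one of $E$ and $\ln\|\upsilon\|^{\Ln}$ has a finite limit at $\tau_0$. Then $E$ is bounded near $\tau_0$, by \eqref{eq:key2}, \eqref{eq:tail} for $N=0$, and $\kappa>0$. Letting $N\to\infty$ in \eqref{eq:tail}, we see that $\Lambda$ has a finite limit at $\tau_0$. By \eqref{eq:key2}, the other function has one as well. Since $\tau_0\in S$ is arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}2]
Put $F=\ln\|\upsilon\|^{\Ln}+\frac{\kappa}{2\pi}\sum e_jL_j$. By \eqref{eq:key2}, $F=o(L)$, so $F$ is locally integrable. On $U\cap S^\circ$ we have $\partial\dbar F=\pi\im\,\Omega$. Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\chi_N=\chi(L/N)$. Since $L$ is pluriharmonic on $U\cap S^\circ$,
\[
|d\chi_N|\le CN^{-1}\sum_j|t_j|^{-1},\qquad|\partial\dbar\chi_N|\le CN^{-2}\sum_j|t_j|^{-2}.
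\]
Both forms are supported in $\{N\le L\le2N\}$, where $|t_j|\ge e^{-2N}$ for all $j$. Each $t_j$ is a coordinate function, so both forms have local $L^1$-norm $O(1/N)$. On their support $F=o(N)$.

Now test the equation on $U\cap S^\circ$ against $\chi_N$ times a test form on $U$, and let $N\to\infty$. The terms with derivatives of $\chi_N$ tend to zero, and we get $\partial\dbar F=\pi\im\,[\Omega]_{L^1}$ on $U$. The Poincar\'e--Lelong formula $\partial\dbar L_j=\pi\im\,\delta_{\Delta_j}$ finishes the proof.
\end{proof}

\begin{rem}\label{rem:ex}
Let $\dim S=1$, $m=0$ and $k=1$. Fix $0<c\le1$. Let $\phi$ be smooth away from the node and equal to $q^c$ near it, where $q=-\ln(|x|^2+|y|^2)$. On a half-neck, $q=2r+O(1)$ and $\partial_rq=2\tanh(L-2r)$. So, up to a continuous function,
\[
E=16\pi c^2\int_{r_0}^{L/2}q^{2c-2}\tanh^2(L-2r)\,dr .
\]
Hence $\nr^{\Ln}$ is continuous exactly when $c<1/2$.

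Near the node, $-\phi$ is plurisubharmonic with an isolated singularity. So $\partial\dbar\phi$ and its square have finite mass, and $\Omega$ is locally integrable. The integral $\int_{X_\tau}|\phi|\,\omega_0$ is bounded. For $c<1$ we have $E=o(L)$, and the curvature is $[\Omega]_{L^1}$. For $c=1$ we have $E=8\pi L+O(1)$, and the curvature is $[\Omega]_{L^1}-4\kappa\,\delta_\Delta$.
\end{rem}

\section{Consequences for the moduli space of curves}\label{s6}

Here $X\to S$ is the plumbing family of Section \ref{s22} with its hyperbolic norm, and $\xi$ is the trivial line bundle.

\begin{proof}[Proof of Corollary \ref{cor:WP}]
The Weil--Petersson form is a constant multiple of $\partial\dbar\ln\|\upsilon\|^{\mathscr L_0}$, see \cite[Theorems D and 5.1]{Fin2}. The Takhtajan--Zograf form is a constant multiple of the Chern form of the Wolpert norm \cite[Theorem 5]{Wol07}. By Theorems \ref{thA}2 and \ref{thB}, both forms have potentials analytic in $(w,t,s)$. Since $t_j\partial_{t_j}s_j=s_j^2/2$, this class of functions is preserved by $\partial_{w_i}$, $t_j\partial_{t_j}$ and their conjugates. The last claim holds because $|t_j|=e^{-1/s_j}$ vanishes to infinite order in $s_j$.
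\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Z}]
Put $N=-n$. Let $(q_i)$ be a holomorphic frame of $\pi_*(\omega_{X/S}\otimes K^N)$, and let $\mathcal G$ be its Gram matrix for the $L^2$-product. The space $H^0(X_\tau,K^n)$ is zero for $n<0$. For $n=0$ it is spanned by $1$, which has constant norm. So, by Serre duality, $\det R^\bullet\pi_*(K^n)^{-1}$ has a holomorphic frame whose squared $L^2$-norm is $1/\det\mathcal G$. By \eqref{eq:L} and Theorems \ref{thA}2 and \ref{thB},
\[
T=e^{F(w,t,\ell)}\,\det\mathcal G\,\prod_j|t_j|^{1/6}
\]
with $F$ analytic. It remains to study $\mathcal G$.

Let $q,q'$ be two elements of the frame. The contribution of $M$ to $\langle q,q'\rangle_{L^2}$ is analytic in $\bp$, by Lemma \ref{le:ref} and Proposition \ref{pr:match}. So is that of the annuli $\{|x_a|\le1,\ r_a\le R\}$, whose inner boundaries move analytically. On the rest of the $j$-th neck use the coordinates \eqref{eq:uv}. Expanding in $u,v$ and substituting $uv=\hat t_j$, we get
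\[
q=\Big(c_0+\sum_{i\ge1}(c_iu^i+c_{-i}v^i)\Big)\Big(\frac{du}{u}\Big)^{N+1}.
\]
The $c_i$ are analytic in $\bp$. For some $\delta>0$, they are $O(e^{(R-\delta)|i|})$ on a fixed complex neighborhood of $\bp=0$. Up to a positive constant, this region contributes
\[
\sum_{i\in\mathbb Z}c_i\overline{c_i'}\int_R^{\pi/\lambda_j-R}e^{-2|i|r}\sn_{\mu_j}(r)^{2N}dr .
\]

The function $\sn_{\mu_j}^{2N}$ has period $\pi/\lambda_j$, and $|\hat t_j|=e^{-\pi/\lambda_j}$. So for $i\ne0$ the integral equals
\[
\int_R^\infty e^{-2|i|r}\sn_{\mu_j}(r)^{2N}dr-|\hat t_j|^{2|i|}\int_{-R}^\infty e^{-2|i|r}\sn_{\mu_j}(r)^{2N}dr .
\]
Since $|\sn_\mu(r)|\le|r|e^{|\mu|^{1/2}|r|}$, this expression is analytic in $\bp$, and is $O(e^{-2|i|R})$ on a fixed complex neighborhood. The sum over $i\neq0$ is therefore analytic. For $i=0$ the integral is
\[
\lambda_j^{-2N-1}\int_0^\pi\sin^{2N}\theta\,d\theta-2\int_0^R\sn_{\mu_j}(r)^{2N}dr .
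\]
The marked points are treated in the same way, with $\hat t=\mu=0$ and $c_i=0$ for $i\le0$. Thus
\[
\mathcal G=\mathcal G_0+\sum_j\lambda_j^{-2N-1}\mathcal G_j,
\]
where $\mathcal G_0,\dots,\mathcal G_k$ are analytic in $\bp$, and $\mathcal G_j$ has rank at most one for $j\ge1$. It follows that $\det\mathcal G\,\prod_j\lambda_j^{2N+1}$ is analytic in $(w,t,\lambda)$. This proves the formula for $T$.

At $\bp=0$, $\mathcal G_j$ is a positive multiple of the squared modulus of the residue at the $j$-th node. If $N\ge1$, the $k$ residues are independent linear forms, because $H^1(\widetilde C,\omega_{\widetilde C}\otimes K^N)=0$. On their common kernel, $\mathcal G_0$ is the $L^2$-product of $C^\circ$, which is positive definite. Hence $P_n(0)>0$.

Finally, by Theorem \ref{thB}, in a small chart $T$ is built from restricted analytic functions, $\ln$ and $\exp$. It is thus definable in $\mathbb R_{\rm an,exp}$, which is o-minimal \cite{DM}. Its critical values in the chart form a definable set of measure zero, hence a finite set. Finitely many such charts cover $\overline{\mathscr M}_{g,m}$.
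\end{proof}

\end{document}
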